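\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\overrightarrow{r}}
\newcommand{\lr}{\overleftarrow{r}}
\newcommand{\up}[1]{D^{\uparrow}_{#1}}
\newcommand{\dn}[1]{D^{\downarrow}_{#1}}
\newcommand{\rg}[2]{[#1\ldots #2]}
\newcommand{\key}{\mathit{key}}

\title{Planar Polyline Simplification has Near-Linear Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polyline simplification asks for a shortest subsequence of the $n$ vertices of a polygonal curve that approximates the curve within a given error. In the two standard variants, Local-Hausdorff and Local-Fr\'echet, each new segment is compared with the part of the curve that it replaces. Bringmann and Chaudhury gave evidence that both variants need cubic time in high dimensions, under every $L_p$-norm with $p\ne 2,\infty$. In the Euclidean plane, the best known bounds are $O(n^2)$ and $O(n^2\log n)$, respectively.

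We give three exact algorithms.
\begin{itemize}
\item \emph{Near-linear time in the plane:} Local-Hausdorff simplification of an arbitrary planar polyline takes deterministic time $O(n\log^9 n)$, under the Euclidean norm or any other fixed semi-algebraic norm. This answers Problem~24 of The Open Problems Project positively for the standard error measure.
\item \emph{Subquadratic time for Fr\'echet:} Local-Fr\'echet simplification in the Euclidean plane takes expected time $O(n^{9/5+\eps})$.
\item \emph{Subcubic time in every dimension:} Euclidean Local-Hausdorff simplification in $\R^d$ reduces to one $(\min,+)$-product, and thus takes expected time $O(dn^2+n^{2.998})$.
\end{itemize}
\end{abstract}

\section{Introduction}

Simplifying a curve is a basic task in cartography, graphics, and trajectory analysis. The input is a polyline $P=\langle v_0,\ldots,v_n\rangle$ and a threshold $\delta>0$. The output is a shortest subsequence $\langle v_{i_0},\ldots,v_{i_h}\rangle$, with $0=i_0<\ldots<i_h=n$, in which each segment has distance at most $\delta$ to the subcurve that it replaces. Following Bringmann and Chaudhury~\cite{BC}, we call this \emph{Local-Hausdorff} or \emph{Local-Fr\'echet} simplification, according to the distance used.

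Imai and Iri~\cite{II} solved the Hausdorff variant in cubic time by computing a shortest path in the graph of all valid shortcuts. Godau~\cite{Godau} did the same for the Fr\'echet variant. Bringmann and Chaudhury~\cite{BC} showed that, under the $\forall\forall\exists$-OV hypothesis, neither variant has an $O(n^{3-\eps}\,\mathrm{poly}(d))$-time algorithm in $(\R^d,L_p)$ for $p\in[1,\infty)\setminus\{2\}$. Their result leaves aside the setting of most applications, in which the dimension is two and the norm is Euclidean.

In this setting, Melkman and O'Rourke~\cite{MO} solved Local-Hausdorff in time $O(n^2\log n)$ in 1988, and Chan and Chin~\cite{CC} removed the logarithm. The shortcut graph can have $\Theta(n^2)$ edges, so a faster algorithm cannot write it down. Agarwal and Varadarajan~\cite{AV} represented the graph by bicliques and obtained time $O(n^{4/3+\eps})$ for the $L_1$-norm and for the vertical error of monotone chains. Whether near-linear time is possible was posed in 2001 as Problem~24 of The Open Problems Project~\cite{TOPP}. To our knowledge, for the Euclidean norm not even time $O(n^{2-\eps})$ was known.

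\subsection{Contribution 1: Near-Linear Time for Local-Hausdorff}

Our main result determines the complexity of the planar problem up to logarithmic factors.

\begin{theorem}[Section~\ref{sec:haus}]\label{thm:haus}
Fix a norm on $\R^2$ whose unit ball is semi-algebraic. Then Local-Hausdorff simplification can be solved deterministically in time $O(n\log^9 n)$.
\end{theorem}

The theorem covers $L_\infty$ and every $L_p$ with rational $p$. It thus improves both the quadratic bound for $L_2$ and the bound of Agarwal and Varadarajan for $L_1$. The polyline may intersect itself and repeat vertices, and we assume no general position.

\subsection{Contribution 2: Subquadratic Time for Local-Fr\'echet}

For Local-Fr\'echet in the Euclidean plane, Buchin et al.~\cite{Buchin22} reached time $O(n^{5/2+\eps})$. Storandt and Zink~\cite{SZ}, building on~\cite{MO,GHMS}, reached $O(n^2\log n)$. Here, too, one can go below the size of the shortcut graph.

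\begin{theorem}[Section~\ref{sec:frechet}]\label{thm:frechet}
For every $\eps>0$, Local-Fr\'echet simplification in the Euclidean plane can be solved by a Las Vegas algorithm in expected time $O(n^{9/5+\eps})$.
\end{theorem}

\subsection{Contribution 3: The Euclidean Norm in High Dimensions}

Bringmann and Chaudhury left open whether the case $p=2$, which their lower bound excludes, admits a faster algorithm. For Local-Hausdorff, the bound $n^{3-\Omega(1/d)}$ of Barequet et al.~\cite{Barequet} approaches cubic as $d$ grows. A short geometric identity, combined with the recent $(\min,+)$-product algorithm of Alman and Vassilevska Williams~\cite{AVW}, gives a saving that is independent of $d$.

\begin{theorem}[Section~\ref{sec:high}]\label{thm:high}
Local-Hausdorff simplification in $(\R^d,L_2)$ can be solved by a Las Vegas algorithm in expected time $O(dn^2+n^{2.998})$.
\end{theorem}

\subsection{Technical Overview}

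\paragraph{Local-Hausdorff}
A shortcut $(i,j)$ is valid if $\overline{v_iv_j}$ meets the disks of radius $\delta$ around $v_i,\ldots,v_j$. As in~\cite{AV}, we split the curve at a middle index $m$ and treat all pairs $i\le m<j$ together. Roughly speaking, such a shortcut can fail in four ways: it can pass below or above a disk, and this disk can come before or after $m$. Each failure resembles a point lying on the wrong side of a line. Combining several such tests by range searching leads to the exponent $4/3$.

We show that three of the four tests can be replaced by comparisons between a number that depends on $i$ and a number that depends on $j$. Comparisons cost only logarithmic factors. The tool is elementary: if a ray from $v_i$ and a ray from $v_j$ point in opposite directions and both meet a convex set, then so does $\overline{v_iv_j}$. Chan and Chin~\cite{CC} use this for the two rays that contain the segment. We use it for rays that are chosen \emph{before the other endpoint is known}.

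We apply this twice. First, every vertex chooses the forward ray and the backward ray that meet the longest runs of consecutive disks. Comparing the slopes chosen by $v_i$ and $v_j$ excludes either all failures from above or all failures from below. Second, a slope shared by a whole group of vertices turns the test for one half of the curve into a comparison of indices.

One geometric test remains. For a shortest path we need only a cheapest $i$ that passes it, for each $j$. We call this subproblem \emph{Ray Clearance} and solve it by searching in two totally monotone matrices.

\paragraph{Local-Fr\'echet}
Now the disks must be met in order, which couples the two halves. What matters is the disk of the first half that is entered last and the disk of the second half that is left first. We cut the curve into blocks of $n^{1/5}$ vertices. If these two disks lie in the blocks of $i$ and $j$, respectively, there are few candidates for them, and range searching applies. Otherwise validity can be read off an interval of slopes precomputed for a vertex and a block.

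\subsection{Further Related Work}

The heuristic of Douglas and Peucker~\cite{DP} has no guarantee on the output size. Agarwal et al.~\cite{AHMW} gave near-linear algorithms whose output is no larger than the optimum for error $\delta/2$, for the Fr\'echet distance and for monotone chains. Global error measures, which we do not treat, are studied in~\cite{KLW,BC,Kerkhof}. Guibas et al.~\cite{GHMS} allow output vertices that are not input vertices.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and recalls two search techniques. Sections~\ref{sec:haus}, \ref{sec:frechet}, and~\ref{sec:high} prove the three theorems. Section~\ref{sec:disc} discusses error minimization and the remaining gaps.

\section{Preliminaries}\label{sec:prelim}

We use the Real RAM in which operations on a constant number of polynomials of constant degree in a constant number of variables, including root finding, take constant time. A point $p\in\R^2$ has coordinates $(p_x,p_y)$, and $v_k=(x_k,y_k)$. We write $\rg ab$ for $\{a,\ldots,b\}$. Let $K$ be the closed ball of radius $\delta$ around the origin. We call $D_k=v_k+K$ the \emph{disk} of $v_k$.

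\begin{definition}[Valid shortcuts]
A directed segment, ray, or line \emph{traverses} a sequence of disks if it contains a point of each, with these points in weakly increasing order. A \emph{shortcut} is a pair $(i,j)$ with $i<j$. It is
\begin{itemize}
\item \emph{Hausdorff-valid} if $\overline{v_iv_j}$ meets each of $D_i,\ldots,D_j$, and
\item \emph{Fr\'echet-valid} if $\overline{v_iv_j}$ traverses $D_i,\ldots,D_j$.
\end{itemize}
\end{definition}

These are the standard reformulations of $\overline{v_iv_j}$ having Hausdorff or Fr\'echet distance at most $\delta$ to $\langle v_i,\ldots,v_j\rangle$; see~\cite{II,GHMS}. We say \emph{valid} when the variant is clear. An optimal simplification is a shortest path from $0$ to $n$ along valid shortcuts.

The first search technique is sequential parametric search, due to Megiddo~\cite{Megiddo}.

\begin{fact}\label{fact:param}
Let $I\subseteq[-1,1]$ be an unknown, possibly empty, closed interval. Suppose that a procedure, given $s$, correctly reports in time $T$ one of $s\in I$, $I\subseteq(s,\infty)$, or $I\subseteq(-\infty,s)$. Suppose that its branchings depend on $s$ only through semi-algebraic conditions of constant complexity. Then $I$ can be computed in time $O(T^2)$.
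\end{fact}

\begin{proof}
To find $\min I$, first test $s=-1$. If $-1\notin I$, maintain an interval $(\alpha,\beta]$ that contains $\min I$ if it exists, and simulate the procedure for all $s\in(\alpha,\beta)$ at once. At each branching, run the procedure on the $O(1)$ critical values and shrink the interval until none is in its interior. In the end the answer is the same throughout $(\alpha,\beta)$, so $\beta$ is the only candidate left to test. Finding $\max I$ is symmetric.
\end{proof}

The second is the matrix searching algorithm of Aggarwal et al., stated here with the order of the columns reversed.

\begin{fact}[\cite{SMAWK}]\label{fact:smawk}
Let $M$ be a matrix over a linearly ordered set, with $N$ rows and columns in total. Suppose that $M[r,c]<M[r,c']$ implies $M[r',c]<M[r',c']$ whenever $r<r'$ and $c<c'$. Then a minimum of every row can be found with $O(N)$ evaluations of entries and $O(N)$ further time.
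\end{fact}

\section{Algorithm for Local-Hausdorff Simplification}\label{sec:haus}

This section proves Theorem~\ref{thm:haus}. We first develop the geometry, then the data structure, and then the algorithm.

\subsection{Replacing segments by rays}

All rays below have a slope in $[-1,1]$. The \emph{rightward} and the \emph{leftward} ray from $p$ with slope $s$ are
\[
\rr(p,s)=\{p+t(1,s)\mid t\ge0\},\qquad \lr(p,s)=\{p-t(1,s)\mid t\ge 0\}.
\]
Sweeping a disk upwards or downwards gives the closed convex sets
\[
\up k=\{z+(0,t)\mid z\in D_k,\ t\ge0\},\qquad \dn k=\{z-(0,t)\mid z\in D_k,\ t\ge0\}.
\]
A segment or ray \emph{clears} $\rg ab$ if it meets $\up k$ for all $k\in\rg ab$. Since $\up k$ lies in a vertical strip, the slopes for which the rightward (or leftward) ray from a given point meets it form a closed set. The same holds for $\dn k$.

\begin{lemma}\label{lem:parallel}
Let $C$ be convex. If $p+au\in C$ and $q-bu\in C$ for a vector $u$ and numbers $a,b\ge0$, then $\overline{pq}$ meets $C$.
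\end{lemma}

\begin{proof}
If $a=0$ then $p\in C$. Otherwise $C$ contains $\frac{b}{a+b}(p+au)+\frac{a}{a+b}(q-bu)=\frac{bp+aq}{a+b}$.
\end{proof}

\begin{observation}\label{obs:basic}
The following hold for every $k$.
\begin{enumerate}
\item[(a)] A convex set meets $D_k$ if and only if it meets both $\up k$ and $\dn k$.
\item[(b)] A rightward ray that meets $\up k$ still does so when its slope is increased. A leftward ray that meets $\up k$ still does so when its slope is decreased. For $\dn k$ the directions are reversed.
\item[(c)] If $\rr(p,s)$ and $\lr(q,s')$ both meet $\up k$ and $s\le s'$, then $\overline{pq}$ meets $\up k$. If both meet $\dn k$ and $s\ge s'$, then $\overline{pq}$ meets $\dn k$.
\end{enumerate}
\end{observation}

\begin{proof}
For the nontrivial direction of (a), let the set contain $z+(0,a)$ and $z'-(0,b)$ with $z,z'\in D_k$ and $a,b\ge0$. By Lemma~\ref{lem:parallel} it meets $\overline{zz'}\subseteq D_k$. Part (b) holds because $\up k$ is closed under moving points up, and $\dn k$ under moving points down. In (c), part (b) lets us replace $s$ by $s'$, and then Lemma~\ref{lem:parallel} applies.
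\end{proof}

\paragraph{Removing the sets $\dn k$.}
Let $f_i$ be the largest $b$ such that some rightward ray from $v_i$ meets all of $D_i,\ldots,D_b$, and fix the slope $\theta_i$ of one such ray. Let $f'_j$ be the smallest $a$ such that some leftward ray from $v_j$ meets all of $D_a,\ldots,D_j$, and fix the slope $\theta'_j$ of one such ray. A shortcut $(i,j)$ is \emph{admissible} if
\[
j\le f_i,\qquad f'_j\le i,\qquad \theta'_j\le\theta_i .
\]
It is \emph{flat} if $v_j\in\rr(v_i,s)$ for some $s\in[-1,1]$. This includes the case $v_i=v_j$.

We work with eight copies of the input, called \emph{frames}. Four are obtained by rotating $P$ and $K$ by multiples of $90^\circ$, and in each of them we choose rays as above. The other four are their mirror images in the $x$-axis, in which we use the mirror images of the chosen rays. Validity does not depend on the frame.

\begin{lemma}\label{lem:admissible}
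An admissible shortcut $(i,j)$ is valid if and only if $\overline{v_iv_j}$ clears $\rg ij$. Every valid shortcut is both flat and admissible in at least one frame.
\end{lemma}

\begin{proof}
If $(i,j)$ is admissible, then $\rr(v_i,\theta_i)$ and $\lr(v_j,\theta'_j)$ both meet $D_k\subseteq\dn k$ for every $k\in\rg ij$. By Observation~\ref{obs:basic}(c), $\overline{v_iv_j}$ meets every such $\dn k$. The first claim now follows from Observation~\ref{obs:basic}(a).

Let $(i,j)$ be valid. It is flat in one of the four rotations, say with slope $s$. Both $\rr(v_i,s)$ and $\lr(v_j,s)$ contain $\overline{v_iv_j}$, so $j\le f_i$ and $f'_j\le i$. Mirroring preserves these properties and negates $\theta_i$ and $\theta'_j$. Hence $\theta'_j\le\theta_i$ holds in this frame or in its mirror image.
\end{proof}

\paragraph{Separating the two halves.}
Fix a frame and an index $m$. For $i\le m<j$ define
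\begin{align*}
\sigma_i&=\min\{s\in[-1,1]\mid \rr(v_i,s)\text{ clears }\rg im\},\\
\tau_j&=\max\{s\in[-1,1]\mid \lr(v_j,s)\text{ clears }\rg{m+1}j\}.
\end{align*}
If the set is empty, the value is undefined. For a slope $s_0$, consider the conditions
\begin{itemize}
\item[($\mathbf C_1$)] $\rr(v_i,s_0)$ clears $\rg{m+1}j$, and $\lr(v_j,\sigma_i)$ clears $\rg im$;
\item[($\mathbf C_2$)] $\lr(v_j,s_0)$ clears $\rg im$, and $\rr(v_i,\tau_j)$ clears $\rg{m+1}j$.
\end{itemize}
For fixed $s_0$, the first ray in each condition depends on only one of $i$ and $j$.

\begin{lemma}\label{lem:split}
Let $i\le m<j$.
\begin{enumerate}
\item[(a)] If $\sigma_i\le s_0\le\tau_j$ and $\mathbf C_1$ or $\mathbf C_2$ holds, then $\overline{v_iv_j}$ clears $\rg ij$.
\item[(b)] If $(i,j)$ is flat and $\overline{v_iv_j}$ clears $\rg ij$, then $\sigma_i$ and $\tau_j$ are defined, $\sigma_i\le\tau_j$, and every $s_0\in[\sigma_i,\tau_j]$ satisfies $\mathbf C_1$ or $\mathbf C_2$.
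\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use Observation~\ref{obs:basic}(c). Under $\mathbf C_1$, apply it to $\rr(v_i,\sigma_i)$ and $\lr(v_j,\sigma_i)$ for $k\in\rg im$, and to $\rr(v_i,s_0)$ and $\lr(v_j,\tau_j)$ for $k\in\rg{m+1}j$. Under $\mathbf C_2$, apply it to $\rr(v_i,\sigma_i)$ and $\lr(v_j,s_0)$ for $k\in\rg im$, and to $\rr(v_i,\tau_j)$ and $\lr(v_j,\tau_j)$ for $k\in\rg{m+1}j$.

(b) Let $v_j\in\rr(v_i,s)$. Both $\rr(v_i,s)$ and $\lr(v_j,s)$ clear $\rg ij$, so $\sigma_i\le s\le\tau_j$. By Observation~\ref{obs:basic}(b), $\mathbf C_1$ holds if $s\le s_0$, and $\mathbf C_2$ holds if $s\ge s_0$.
\end{proof}

\subsection{Ray queries}

Let $h_k(s,x)$ be the least $y$ such that $\lr((x,y),s)$ meets $\up k$, or $\infty$ if there is none. Thus $\lr(q,s)$ meets $\up k$ if and only if $q_y\ge h_k(s,q_x)$.

\begin{lemma}\label{lem:ds}
After $O(n\log^3n)$ preprocessing, the following queries take time $O(\log^3n)$.
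\begin{enumerate}
\item[(a)] Given $a,b,s,x$, compute $\max_{k\in\rg ab}h_k(s,x)$.
\item[(b)] Given $a,b$ and a leftward or rightward ray, find the first and the last $k\in\rg ab$ such that the ray misses $\up k$, if any. The same holds with $\dn k$ in place of $\up k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the convex function $\psi\colon[-w,w]\to\R$ describe the lower boundary of $K$. Then
\[
h_k(s,x)=y_k+s(x-x_k)+\min\{\psi(\xi)-s\xi\mid -w\le\xi\le\min(w,x-x_k)\}.
\]
Let $c$ be the smallest minimizer of $\psi(\xi)-s\xi$ on $[-w,w]$. By convexity,
\[
h_k(s,x)=\begin{cases}
(y_k-sx_k)+sx+\psi(c)-sc&\text{if }x_k\le x-c,\\
y_k+\psi(x-x_k)&\text{if }x-c<x_k\le x+w,\\
\infty&\text{if }x_k>x+w.
\end{cases}
\]
Build a range tree with primary key $k$ and secondary key $x_k$. Its canonical subsets have total size $O(n\log^2n)$. For each canonical subset store the convex hull of its points $v_k$, and the upper envelope of its functions $x\mapsto y_k+\psi(x-x_k)$ over their common domain. The difference of two translates of a convex function is monotone. So the envelope of $N$ functions has $O(N)$ pieces, and merging computes it in time $O(N\log N)$.

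At a primary node, each of the three cases corresponds to $O(\log n)$ canonical subsets. Each subset is handled by a binary search on its hull in the first case, and on its envelope in the second. A primary node thus costs $O(\log^2n)$. The range $\rg ab$ consists of $O(\log n)$ primary nodes, which gives (a).

The same computation decides whether a leftward ray clears the range of a primary node. For (b), find the first or last of the $O(\log n)$ nodes that is not cleared, and descend from it to a leaf. Rightward rays and the sets $\dn k$ are handled by reflected copies of the structure.
\end{proof}

Each branching in these queries involves only the query ray and $O(1)$ stored numbers. The queries can therefore be used inside Fact~\ref{fact:param}.

\begin{lemma}\label{lem:slopes}
Each value $\sigma_i$ or $\tau_j$ can be computed in time $O(\log^6n)$. Each pair $(f_i,\theta_i)$ or $(f'_j,\theta'_j)$ can be computed in time $O(\log^7n)$.
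\end{lemma}

\begin{proof}
The slopes $s$ for which $\rr(v_i,s)$ meets all of $D_i,\ldots,D_b$ form a closed interval, by Observation~\ref{obs:basic}. A missed set $\up k$ shows that $s$ is too small, and a missed set $\dn k$ shows that it is too large. By Lemma~\ref{lem:ds} and Fact~\ref{fact:param}, we can compute the interval in time $O(\log^6n)$. Binary search on $b$ gives $f_i$ and $\theta_i$. Taking $b=m$ and ignoring the sets $\dn k$ gives $\sigma_i$. The other values are symmetric.
\end{proof}

\subsection{An $O(n\log^9n)$ algorithm}

We compute for every $j$ the size $\kappa(j)$ of an optimal simplification of $\langle v_0,\ldots,v_j\rangle$. Algorithm~\ref{alg} does this using one subroutine. For each $j\in\rg{m+1}b$, the call \textsc{Relax}$(a,m,b)$ sets
\[
\kappa(j)\gets\min\bigl(\kappa(j),\ 1+\min\{\kappa(i)\mid i\in\rg am,\ (i,j)\text{ is valid}\}\bigr).
\]
Whenever $\kappa(j)$ decreases we record the responsible $i$, so that the simplification can be traced back.

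\begin{algorithm}[H]
\caption{Computing an optimal simplification}\label{alg}
\begin{algorithmic}[1]
\State Build the structures of Lemma~\ref{lem:ds} and compute all $f_i,\theta_i,f'_i,\theta'_i$ for the eight frames
\State Set $\kappa(0)\gets1$ and $\kappa(j)\gets\infty$ for $j>0$, and call \textsc{Solve}$(0,n)$
\Procedure{Solve}{$a,b$}
\If{$a<b$}
\State $m\gets\lfloor(a+b)/2\rfloor$
\State \textsc{Solve}$(a,m)$; \ \textsc{Relax}$(a,m,b)$; \ \textsc{Solve}$(m+1,b)$
\EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

When \textsc{Solve}$(a,b)$ starts, the values $\kappa(i)$ with $i<a$ are final, and all valid shortcuts from these indices into $\rg ab$ have been taken into account. This follows by induction and proves correctness. Step~1 takes time $O(n\log^7n)$. Below we implement \textsc{Relax} in time $O(N\log^8n)$, where $N=b-a+1$. Summing over the $O(\log n)$ levels of the recursion then yields Theorem~\ref{thm:haus}.

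\subsection{Implementing \textsc{Relax}}

\subsubsection{Ray Clearance}

The following auxiliary problem refers to a polyline that has been preprocessed as in Lemma~\ref{lem:ds}.

\begin{definition}
An instance of \emph{Ray Clearance} consists of an index $m$, a list $X$ of pairs $(i,s)$ with $i\le m$ and $s\in[-1,1]$, and a list $Q$ of points. A pair $(i,s)\in X$ and a point $q\in Q$ \emph{match} if $\lr(q,s)$ clears $\rg im$. The elements of one of the two lists carry weights. The goal is to find, for each element of the other list, a matching element of minimum weight, or to report that there is none.
\end{definition}

We describe matching in two ways, one for searching in $X$ and one for searching in $Q$. Let
\[
H(i,s,x)=\max_{k\in\rg im}h_k(s,x),
\]
and let $t(q,s)$ be the largest $k\le m$ such that $\lr(q,s)$ misses $\up k$, or $-1$ if there is none. Then
\begin{equation}\label{eq:match}
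(i,s)\text{ and }q\text{ match}\iff H(i,s,q_x)\le q_y\iff t(q,s)<i .
\end{equation}

\begin{lemma}\label{lem:mono1}
Let $i\le i'\le m$ and $x\le x'$, and let $s,s'$ be any slopes. If $H(i,s,x)<H(i',s',x)$, then $H(i,s,x')<H(i',s',x')$.
\end{lemma}

\begin{proof}
The value $H(i,s,x)$ is finite. Put $q=(x,H(i,s,x))$ and $q'=q+(x'-x)(1,s)$. The ray $\lr(q,s)$ clears $\rg im$ and is contained in $\lr(q',s)$. Hence $H(i,s,x')\le q'_y$.

By assumption, $\lr(q,s')$ misses $\up k$ for some $k\in\rg{i'}m\subseteq\rg im$. Let $C$ be the set of points whose leftward ray of slope $s'$ meets $\up k$. It is the Minkowski sum of $\up k$ and a ray, so it is convex. It contains $\up k$ but not $q$. Choose $z\in\lr(q,s)\cap\up k$. Since $z\in C$ and $q\in\overline{zq'}$, we have $q'\notin C$. Thus $q'_y<h_k(s',x')\le H(i',s',x')$.
\end{proof}

For the second description, ties must be broken with care. We order the pairs
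\[
\key(q,s)=\bigl(t(q,s),\ sq_x-q_y\bigr)
\]
lexicographically. Among parallel rays with the same value of $t$, this prefers the one on the highest line.

\begin{lemma}\label{lem:mono2}
Let $q_x\le q'_x$ and $s\le s'$. If $\key(q,s)<\key(q',s)$, then $\key(q,s')<\key(q',s')$.
\end{lemma}

\begin{proof}
Let $\ell$ be the line through $q$ with slope $s$. If $q'$ were on or above $\ell$, then $\lr(q',s)$ would pass through or above every point of $\lr(q,s)$. Both components of $\key(q',s)$ would then be at most those of $\key(q,s)$, contrary to the assumption. So $q'$ lies strictly below $\ell$, and
\begin{equation}\label{eq:below}
q'_y-q_y<s(q'_x-q_x)\le s'(q'_x-q_x).
\end{equation}
In particular, the second component of $\key(q,s')$ is smaller than that of $\key(q',s')$. It remains to prove $t(q,s')\le t(q',s')$.

Let $t(q',s')<k\le m$. We show that $\lr(q,s')$ meets $\up k$. By Observation~\ref{obs:basic}(b) and the assumption,
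\[
k>t(q',s')\ge t(q',s)\ge t(q,s).
\]
So $\up k$ contains points $z'\in\lr(q',s')$ and $z\in\lr(q,s)$. There are two cases.
\begin{itemize}
\item If $z'_x\le q_x$, then by \eqref{eq:below} the ray $\lr(q,s')$ passes above $z'$, and thus meets $\up k$.
\item Otherwise $z_x\le q_x<z'_x$. The point $z$ lies on $\ell$. The point $z'$ lies on or below $\lr(q',s)$, and hence below $\ell$. Therefore $\overline{zz'}\subseteq\up k$ passes through or below $q$, and $q$ itself belongs to $\up k$.\qedhere
\end{itemize}
\end{proof}

\begin{theorem}\label{thm:clearance}
Ray Clearance with $|X|+|Q|=N=O(n)$ can be solved in time $O(N\log^4n)$.
\end{theorem}

\begin{proof}
First ignore the weights. Consider the matrix of the values $H(i,s,q_x)$, with rows $Q$ sorted by $q_x$ and columns $X$ sorted by $i$. Consider also the matrix of the values $\key(q,s)$, with rows $X$ sorted by $s$ and columns $Q$ sorted by $q_x$. By Lemmas~\ref{lem:mono1} and~\ref{lem:mono2}, Fact~\ref{fact:smawk} applies to both. Each entry costs $O(\log^3n)$ by Lemma~\ref{lem:ds}. By \eqref{eq:match}, the row minima tell us which elements of $Q$ and of $X$ have a match. This takes time $O(N\log^3n)$.

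Now split the weighted list into a lighter and a heavier half. Determine which elements of the other list have a match in the lighter half. Recurse on these elements with the lighter half, and on the remaining elements with the heavier half. When only one weighted element is left, test it directly. The recursion has depth $O(\log n)$, and the instances on each level have total size at most $N$.
\end{proof}

\subsubsection{Implementing \textsc{Relax} using Ray Clearance}

We enforce comparisons by the usual divide and conquer for dominance. The \emph{size} of a product $A\times B$ is $|A|+|B|$.

\begin{observation}\label{obs:compare}
Let $A\times B$ have size $N$, and let numbers $\alpha_i$ for $i\in A$ and $\beta_j$ for $j\in B$ be given. In time $O(N\log N)$ we can write $\{(i,j)\mid\alpha_i\le\beta_j\}$ as a union of products of total size $O(N\log N)$. Each product comes with one of the given numbers, $s_0$, such that $\alpha_i\le s_0\le\beta_j$ for all of its pairs.
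\end{observation}

\begin{proof}
Sort all numbers, putting those of $A$ first in case of ties, and split the list in the middle. Output the product of the elements of $A$ in the first half and the elements of $B$ in the second half, together with the last number of the first half. Recurse on both halves.
\end{proof}

The subroutine \textsc{Relax}$(a,m,b)$ performs the following steps in each frame.
\begin{enumerate}
\item Compute $\sigma_i$ for $i\in\rg am$ and $\tau_j$ for $j\in\rg{m+1}b$. Discard the indices whose value is undefined.
\item Apply Observation~\ref{obs:compare} to the comparison $\sigma_i\le\tau_j$. For each resulting product $A\times B$, with its slope $s_0$, perform steps 3 and 4.
\item (Condition $\mathbf C_1$.) For each $i\in A$, use Lemma~\ref{lem:ds} to find the largest $c_i\in\rg mb$ such that $\rr(v_i,s_0)$ clears $\rg{m+1}{c_i}$. Apply Observation~\ref{obs:compare} three times to write the pairs in $A\times B$ with
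\[
j\le\min(f_i,c_i),\qquad f'_j\le i,\qquad\theta'_j\le\theta_i
\]
as a union of products $A'\times B'$. For each of them solve Ray Clearance on the pairs $(i,\sigma_i)$, $i\in A'$, with weights $\kappa(i)$, and the points $v_j$, $j\in B'$. If $i$ is returned for $j$, set $\kappa(j)\gets\min(\kappa(j),\kappa(i)+1)$.
\item (Condition $\mathbf C_2$.) For each $j\in B$, find the smallest $c'_j\in\rg a{m+1}$ such that $\lr(v_j,s_0)$ clears $\rg{c'_j}m$. Write the pairs in $A\times B$ with
\[
j\le f_i,\qquad\max(f'_j,c'_j)\le i,\qquad\theta'_j\le\theta_i
\]
as a union of products. The remaining test is whether $\rr(v_i,\tau_j)$ clears $\rg{m+1}j$. After reversing the polyline and reflecting the plane in the $y$-axis, this is Ray Clearance with index $n-m-1$, pairs $(n-j,-\tau_j)$, and the reflected points $v_i$. Here the points carry the weights $\kappa(i)$. Solve it for each product and update $\kappa$ as in step~3.
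\end{enumerate}

Every pair used in an update is admissible and satisfies $\mathbf C_1$ or $\mathbf C_2$ with $\sigma_i\le s_0\le\tau_j$. It is valid by Lemmas~\ref{lem:split}(a) and~\ref{lem:admissible}. Conversely, let $(i,j)$ be valid with $a\le i\le m<j\le b$. By Lemma~\ref{lem:admissible} it is flat and admissible in some frame. By Lemma~\ref{lem:split}(b) it belongs to a product of step~2 in that frame, and it satisfies $\mathbf C_1$ or $\mathbf C_2$ for the slope $s_0$ of that product. So it is a match in one of the Ray Clearance instances, and afterwards $\kappa(j)\le\kappa(i)+1$. Hence the subroutine is correct.

Step~1 takes time $O(N\log^6n)$. The products of step~2 have total size $O(N\log n)$, so all values $c_i$ and $c'_j$ cost $O(N\log^4n)$. After three more comparisons, the Ray Clearance instances have total size $O(N\log^4n)$. By Theorem~\ref{thm:clearance} they take time $O(N\log^8n)$. This completes the proof of Theorem~\ref{thm:haus}.

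\section{Algorithm for Local-Fr\'echet Simplification}\label{sec:frechet}

We now prove Theorem~\ref{thm:frechet}, so the disks are Euclidean. We use the multi-level range searching structure of Agarwal et al.~\cite[Appendix~A]{AAEKS}. In the setting below it answers a query in time $|A|/S^{1/t}$ after expected preprocessing time $S$, for any $S\in[|A|,|A|^t]$, up to factors $|A|^\eps$. Balancing the two costs gives the following.

\begin{fact}[\cite{AAEKS}]\label{fact:range}
Let $A$ and $B$ be sets of $O(n)$ objects, each described by $O(1)$ real parameters, and let $A$ be weighted. Let a relation between them be given by a fixed Boolean combination of polynomial inequalities, each of which involves at most $t$ parameters of either object, where $t\ge2$. Then we can find a related element of minimum weight for every element of $B$ in expected total time
\[
O\bigl(n^{\eps}\,((|A||B|)^{t/(t+1)}+|A|+|B|)\bigr).
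\]
\end{fact}

We first test the shortcut $(0,n)$ in linear time. If it is invalid, an optimal simplification uses no shortcut with $v_i=v_j$, since such a shortcut can be merged with a neighboring one. Working in the four rotations, it thus suffices to handle shortcuts with $x_i<x_j$ and slope $s_{ij}\in[-1,1]$.

Cut $\rg0n$ into \emph{blocks} of $g=\lceil n^{1/5}\rceil$ consecutive indices, the last one possibly shorter. We run the recursion of Algorithm~\ref{alg}, but split only between blocks. A single block is solved by testing all its shortcuts in time $O(g^3)$, which is $O(ng^2)$ overall. It remains to implement \textsc{Relax}.

\subsection{Intervals of slopes}

A segment, ray, or line traverses $D_a,\ldots,D_b$ if and only if it traverses every pair $D_k,D_l$ with $a\le k\le l\le b$. Indeed, given the condition on pairs, we may choose for $D_l$ the latest of the entry points into $D_a,\ldots,D_l$.

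\begin{observation}\label{obs:pair}
For any $p,k,l$, the slopes $s$ for which $\rr(p,s)$ traverses $D_k,D_l$ form a closed interval, possibly empty.
\end{observation}

\begin{proof}
Closedness follows from compactness. If $p$ is in both disks, every slope qualifies. If $p\in D_k\setminus D_l$, we may replace $k$ by $l$. So assume $p\notin D_k$. The map $\pi\colon p+t(1,s)\mapsto(s,1/t)$ is projective on the halfplane $t>0$ and preserves convexity. Our set is the projection to the first coordinate of the convex set
$\{(s,\mu,\mu')\mid (s,\mu)\in\pi(D_k),\ (s,\mu')\in\pi(D_l),\ \mu\ge\mu',\ |s|\le1\}$.
\end{proof}

Let $W(i,b)$ be the set of slopes $s$ for which $\rr(v_i,s)$ traverses $D_i,\ldots,D_b$. Let $W'(j,a)$ be the set of those for which $\lr(v_j,s)$ traverses $D_j,D_{j-1},\ldots,D_a$. Both are closed intervals.

We will use \emph{segment queries}: given $z\in\rr(p,s)$ and a range of indices, find a disk in the range that $\overline{pz}$ misses, if any. By Observation~\ref{obs:basic}, the segment meets $D_k$ if and only if $\rr(p,s)$ and $\lr(z,s)$ both meet $\up k$ and $\dn k$. So Lemma~\ref{lem:ds} answers a segment query in time $O(\log^3n)$.

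\begin{lemma}\label{lem:W}
The intervals $W(i,b)$, for all $i$ and all last indices $b\ge i$ of blocks, can be computed in time $O(ng^4+(n^2/g)\log^6n)$. The same holds for the intervals $W'(j,a)$, where $a\le j$ is the first index of a block.
\end{lemma}

\begin{proof}
Represent the line $y=sx+c$ by the point $(s,c)$. For a block $J$, consider the lines tangent to one of its circles, and the lines through an intersection point of two distinct circles of $J$. They form $O(g^2)$ algebraic curves of bounded degree. Build the arrangement of these curves, which has $O(g^4)$ faces of all dimensions, together with a point location structure.

Within a face, the set of disks of $J$ met by the line is constant, and so is the weak order of the endpoints of their chords. This is because two endpoints can merge or separate only at a tangency or at an intersection point of circles. In time $O(g)$ per face, we store a pair $k\le l$ in $J$ that the lines of the face do not traverse. If there is none, we store an index $l\in J$ whose disk they leave first. For all blocks this takes time $O((n/g)\cdot g^5)$.

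For the block containing $i$, we compute $W(i,b)$ directly from $O(g^2)$ pairs. Suppose that $W(i,b)$ is known and $J=\rg{b+1}{b'}$ is the next block. To test whether $s\in W(i,b')$, first check that $s\in W(i,b)$. Then locate the line through $v_i$ with slope $s$. If its face stores a pair, the ray does not traverse that pair. Otherwise let $z$ be the point where the line leaves the stored disk $D_l$. If $z$ is to the left of $v_i$, the ray does not traverse the pair $D_l,D_l$. If not, make a segment query for $\overline{v_iz}$ and $\rg ib$. A missed disk $D_k$ gives a pair $D_k,D_l$ that is not traversed. If no disk is missed, all pairs are traversed and $s\in W(i,b')$.

Whenever the test fails, $W(i,b)$ or Observation~\ref{obs:pair} provides, in constant time, an interval that contains $W(i,b')$ but not $s$. Hence Fact~\ref{fact:param} computes $W(i,b')$ in time $O(\log^6n)$. The intervals $W'$ are symmetric.
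\end{proof}

\subsection{Sectors}

Fix the last index $m$ of a block, and let $i\le m<j$. For $s\in W(i,m)$ and $k\in\rg im$, let $e_k(i,s)$ be the smallest $x$-coordinate in $\rr(v_i,s)\cap D_k$. For $s\in W'(j,m+1)$ and $l\in\rg{m+1}j$, let $e'_l(j,s)$ be the largest $x$-coordinate in $\lr(v_j,s)\cap D_l$. In a traversal we may choose the points for $D_i,\ldots,D_m$ as early as possible, and those for $D_{m+1},\ldots,D_j$ as late as possible. Therefore $(i,j)$ is valid if and only if $s=s_{ij}$ satisfies
\begin{equation}\label{eq:frechet}
s\in W(i,m)\cap W'(j,m+1)\qquad\text{and}\qquad\max_{k\in\rg im}e_k(i,s)\le\min_{l\in\rg{m+1}j}e'_l(j,s).
\end{equation}

For each $k\ge i$ \emph{in the block of $i$}, the \emph{sector} $S(i,k)$ is the set of $s\in W(i,m)$ for which $k$ attains the maximum in \eqref{eq:frechet}. For each $l\le j$ in the block of $j$, the sector $S'(j,l)$ is the set of $s\in W'(j,m+1)$ for which $l$ attains the minimum. Sectors correspond to arcs of the wavefront of Melkman and O'Rourke, and the single-crossing property used below is known in that setting~\cite{MO,SZ}.

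\begin{lemma}\label{lem:sector}
Every sector is a closed interval, possibly empty, and can be computed in time $O(\log^6n)$.
\end{lemma}

\begin{proof}
We claim that for each $k'\in\rg im$, the set $Z_{k'}=\{s\in W(i,m)\mid e_k(i,s)\ge e_{k'}(i,s)\}$ is a closed interval. If the two disks coincide or one of them contains $v_i$, then $Z_{k'}$ is empty or all of $W(i,m)$. Otherwise both functions are continuous, and it suffices to show that they agree at most once.

Suppose that two rays from $v_i$ have common entry points $z\ne z'$ into both disks. These are the intersection points of two congruent circles, so $z+z'=v_k+v_{k'}$. At an entry point we have $\langle z-v_k,v_i-z\rangle\ge0$, and likewise for $k'$. Adding these gives $\langle z-z',v_i-z\rangle\ge0$. By symmetry, $\langle z'-z,v_i-z'\rangle\ge0$. The sum of the last two inequalities is $-\|z-z'\|^2\ge0$, a contradiction.

Thus $S(i,k)=\bigcap_{k'}Z_{k'}$ is a closed interval. To test a slope $s\in W(i,m)$, make a segment query for the range $\rg im$ and the segment from $v_i$ to the entry point into $D_k$. If no disk is missed then $s\in S(i,k)$. If $D_{k'}$ is missed, then $Z_{k'}$ contains the sector but not $s$. Now apply Fact~\ref{fact:param}. The sectors $S'(j,l)$ are symmetric.
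\end{proof}

The slopes of $W(i,m)$ that lie in no sector of $i$ form $O(g)$ intervals, the \emph{gaps} of $i$. The gaps of $j$ are defined in the same way within $W'(j,m+1)$. Let $a_i$ be the first index after the block of $i$, and let $b_j$ be the last index before the block of $j$.

\begin{lemma}\label{lem:cases}
The shortcut $(i,j)$ is valid if and only if one of the following holds for $s=s_{ij}$.
\begin{enumerate}
\item[(1)] There are $k,l$ such that $s\in S(i,k)\cap S'(j,l)$ and $\overline{v_iv_j}$ traverses $D_k,D_l$.
\item[(2)] The slope $s$ lies in a gap of $j$ and in $W(i,b_j)$.
\item[(3)] The slope $s$ lies in a gap of $i$ and in $W'(j,a_i)$.
\end{enumerate}
In (1), it does not matter which sectors containing $s$ are chosen.
\end{lemma}

\begin{proof}
If $s\in S(i,k)\cap S'(j,l)$, then \eqref{eq:frechet} reads $e_k(i,s)\le e'_l(j,s)$. This says that $\overline{v_iv_j}$ traverses $D_k,D_l$. A valid shortcut not covered by this case has its slope in a gap of $i$ or $j$, and then it clearly satisfies (2) or (3).

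Conversely, assume (2). Then $s\in W(i,m)\cap W'(j,m+1)$. Let $l$ attain the minimum in \eqref{eq:frechet}. No index in the block of $j$ attains it, so $l\le b_j$ and $e'_l(j,s)<e'_j(j,s)=x_j$. Hence the whole line through $v_i$ and $v_j$ leaves $D_l$ at $x$-coordinate $e'_l(j,s)$. Since $s\in W(i,b_j)$, the ray $\rr(v_i,s)$ traverses $D_k,D_l$ for every $k\in\rg im$. So $e_k(i,s)\le e'_l(j,s)$, and \eqref{eq:frechet} holds. Case (3) is symmetric.
\end{proof}

\subsection{Implementing \textsc{Relax} using range searching}

Consider a call with $N$ indices. All its sectors and gaps are computed in time $O(Ng\log^6n)$. Suppose that an interval of slopes is stored with $i$. Given $x_i<x_j$, the slope $s_{ij}$ lies in this interval exactly if $v_j$ lies between two lines through $v_i$. Each of these two inequalities uses two coefficients of a line and two coordinates of a point. The same holds for an interval stored with $j$. We treat the $O(1)$ types of open and closed intervals separately.

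For case (2) of Lemma~\ref{lem:cases}, handle each block $J$ of the second half by itself. The weighted objects are the indices $i$, with weights $\kappa(i)$ and intervals $W(i,\min J-1)$. The other objects are the $O(g^2)$ gaps of the indices in $J$. Fact~\ref{fact:range} with $t=2$ takes time $O(n^{\eps}((ng^2)^{2/3}+n))=O(n^{1+\eps})$. Over all blocks this is $O((N/g)\,n^{1+\eps})$. Case (3) is the same, with the weights on the gaps.

For case (1), sort the $O(Ng)$ endpoints of all sectors, and select every $N$-th one as well as $\pm1$. The selected values and the open intervals between them partition $[-1,1]$ into $O(g)$ \emph{pieces}. For each piece, keep all sectors that meet it without containing it. There are $O(N)$ of them, since this happens only for an open piece that contains an endpoint of the sector. For each vertex, also keep one sector that contains the piece, if there is one.

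Apply Fact~\ref{fact:range} to the $O(N)$ kept sectors, with the relation in (1). Traversing $D_k,D_l$ is a fixed semi-algebraic condition on $(v_i,v_k)$ and $(v_j,v_l)$, so $t=4$. Every related pair gives a valid shortcut. Every shortcut satisfying (1) appears as a related pair for the piece that contains its slope. All pieces together take time $O(gN^{8/5}n^{\eps}+Ng^2)$.

We sum over the recursion, add the cost of Lemma~\ref{lem:W}, and absorb logarithms into $n^\eps$. The expected running time is
\[
O\bigl(n^{\eps}\,(ng^4+n^2/g+gn^{8/5})\bigr)=O(n^{9/5+\eps}),
\]
which proves Theorem~\ref{thm:frechet}.

\section{Algorithm for the Euclidean Norm in High Dimensions}\label{sec:high}

Whether a segment meets a Euclidean ball can be read off the lengths of the tangents from its endpoints.

\begin{lemma}\label{lem:tangent}
Let $p,q\in\R^d$ lie outside the closed ball of radius $\delta$ around $c$. Then $\overline{pq}$ meets the ball if and only if
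\[
\sqrt{\|p-c\|^2-\delta^2}+\sqrt{\|q-c\|^2-\delta^2}\le\|p-q\|.
\]
\end{lemma}

\begin{proof}
Take a line through $p$ and $q$, and let $h$ be its distance from $c$. Let $a\le b$ be the positions of the two points on this line, measured from the projection of $c$. If $h>\delta$, the segment misses the ball, and the left side exceeds $|a|+|b|\ge b-a$.

Otherwise put $w=\sqrt{\delta^2-h^2}$. Then $|a|,|b|>w$, and the left side is $\sqrt{a^2-w^2}+\sqrt{b^2-w^2}$. If $a<0<b$, the segment meets the ball and this sum is at most $b-a$. If not, the segment misses the ball, and by symmetry we may assume $w<a\le b$. Then $\sqrt{b^2-w^2}\ge b-w>b-a$.
\end{proof}

In time $O(dn^2)$, compute the matrix
\[
T[i,k]=\begin{cases}\sqrt{\|v_i-v_k\|^2-\delta^2}&\text{if }i<k\text{ and }\|v_i-v_k\|>\delta,\\-\infty&\text{otherwise.}\end{cases}
\]
The sum $T[i,k]+T[k,j]$ is finite exactly if $i<k<j$ and $D_k$ contains neither $v_i$ nor $v_j$. By Lemma~\ref{lem:tangent}, the shortcut $(i,j)$ is therefore Hausdorff-valid if and only if
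\[
\max_k\,\bigl(T[i,k]+T[k,j]\bigr)\le\|v_i-v_j\|.
\]
Replace $-\infty$ by a sufficiently negative number and negate the matrix. All left sides are then given by one $(\min,+)$-product of real matrices. Alman and Vassilevska Williams~\cite{AVW} compute such a product with a Las Vegas algorithm in expected time $O(n^{2.998})$. A breadth-first search in the shortcut graph completes the proof of Theorem~\ref{thm:high}. Any faster $(\min,+)$-product algorithm improves the bound accordingly.

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:haus} also applies to the variant in which a bound on the size is given and the error is minimized. Suppose that the norm is Euclidean and the coordinates are integers in $[-U,U]$, with $U\ge2$. The squared error of any simplification is the squared distance from a vertex to a segment between two vertices. It is thus a rational number in $[0,8U^2]$ with denominator at most $8U^2$. Two distinct such numbers differ by at least $1/(64U^4)$. Binary search on $\delta^2$ therefore finds an exactly optimal simplification in time $O(n\log^9n\log U)$.

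We have not optimized the power of the logarithm, and a bound close to $O(n\log n)$ would be of practical interest. For Local-Fr\'echet our result falls short of near-linear time. The obstacle is case~(1) of Lemma~\ref{lem:cases}, where the deciding constraint involves one disk from each half, so that neither endpoint can account for it in advance. Whether this makes Local-Fr\'echet inherently harder than Local-Hausdorff in the plane remains open.

\end{document}
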